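\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cone}{\mathcal C}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\im}{Im}

\title{On the rigidity of generic closed surfaces in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Euler's rigidity conjecture holds generically for smooth surfaces. Among the $C^r$-immersions of a closed orientable surface into $\RR^3$, $3\le r\le\infty$, an open and dense set consists of immersions that admit no nontrivial isometric deformation. Near each of them the intrinsic metric determines the surface up to a rigid motion, with a Lipschitz estimate. The main step is dynamical: by means of monotone perturbations we show that the flow formed by the asymptotic lines can be made Morse--Smale by a $C^\infty$-small change of the surface.

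\smallskip
\noindent\textbf{Keywords:} rigidity of surfaces, asymptotic lines, Morse--Smale flows, generic properties.
\end{abstract}

\section{Introduction}

\subsection{Can a closed surface be bent?}

A conjecture that goes back to Euler says that a closed surface in $\RR^3$ cannot be deformed continuously without changing its intrinsic metric, except by rigid motions. For smooth surfaces it is one of the oldest problems of differential geometry; see the problem lists \cite{Yau}, \cite{Gho} and the surveys \cite{IS}, \cite[Ch.~12]{Spi}. Some smoothness is necessary, since in class $C^1$ the constructions of Nash and Kuiper \cite{Nas}, \cite{Kui} leave no rigidity at all.

The classical positive results concern special surfaces. Ovaloids are rigid by the theorems of Liebmann, Blaschke and Cohn-Vossen (see \cite{Spi}). A.~D.~Alexandrov \cite{Ale} proved rigidity of analytic surfaces of minimal total absolute curvature. L.~Nirenberg \cite{Nir} extended this to smooth surfaces under additional assumptions, one of which restricts closed asymptotic lines; for later work see \cite{HK}, \cite{Din}. In the opposite direction, S.~Cohn-Vossen \cite{CV} found closed surfaces of revolution with nontrivial infinitesimal bendings. The difficulty with a general surface is that the equation of bendings is elliptic where the curvature is positive and hyperbolic where it is negative.

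Polyhedra are understood much better. R.~Connelly \cite{Con} constructed a flexible polyhedral sphere, but such examples are exceptional: H.~Gluck \cite{Glu} proved that almost all triangulated spheres are rigid, and A.~Fogelsanger \cite{Fog} did the same in arbitrary genus. We address the smooth counterparts of these theorems:
\begin{itemize}
\item Is a generic smooth closed surface infinitesimally rigid?
\item Does Euler's conjecture hold for a generic smooth closed surface?
\end{itemize}
To our knowledge, both questions have been open even for surfaces diffeomorphic to the sphere. We answer them affirmatively for all orientable surfaces, in particular for all embedded ones.

\subsection{The main results}

Throughout, $M$ is a closed connected oriented surface. The terms used here are defined in section~\ref{s:prelim}.

\paragraph{Rigidity.}
\begin{itemize}
\item \emph{For every $3\le r\le\infty$, an open and dense set of $C^r$-immersions $M\to\RR^3$ consists of immersions with a $C^3$-neighborhood in which any two isometric immersions are congruent (Theorem~\ref{t:main}). These immersions admit no nontrivial isometric deformation (Corollary~\ref{c:flex}).}

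\item \emph{A topologically generic smooth immersion is infinitesimally rigid (Theorem~\ref{t:inf}).}

\item[] The first statement does not follow from the second one. A deformation need not be differentiable in its parameter, and a linearized equation of mixed type need not satisfy any estimate. We make no claim about the exceptional surfaces, about non-orientable ones, or about isometric immersions far from the given one.
\end{itemize}

\paragraph{Asymptotic lines.}
The two families of asymptotic lines lift to a single flow on a closed oriented surface, which we call the characteristic flow. It supplies the missing estimate.
\begin{itemize}
\item \emph{For a $C^\infty$-dense set of immersions the characteristic flow is Morse--Smale (Lemma~\ref{l:dense} and Proposition~\ref{p:MS}).}

\item \emph{For such immersions infinitesimal rigidity implies rigidity in a whole $C^3$-neighborhood (Proposition~\ref{p:MSesc} and Theorem~\ref{t:crit}).}
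\end{itemize}

\paragraph{Origins of the method.}
We follow the scheme by which A.~Okunev and I.~Shilin \cite{OS} prove generic Lyapunov stability of attractors of step skew products. They add the same small constant to all fiber maps. This is small in every $C^r$, and since the maps preserve orientation, the displacements along an arbitrarily long orbit cannot cancel. The intermediate value theorem then produces the required orbit, and the semicontinuity lemma gives genericity. For unconstrained flows on surfaces, monotone perturbations go back to M.~Peixoto \cite{Pei}, and we also use his induction on separatrices (cf.\ \cite[Ch.~4]{PM}).

Here only the surface may be perturbed, not the flow, and every perturbation moves both families of asymptotic lines. The main new point is that monotone perturbations nevertheless exist. One is the passage to a parallel surface. The other is a small rapid corrugation, whose second-order effect pushes all orbits to the same side.

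Structural stability of asymptotic lines was studied in \cite{GGS}. The link between Morse--Smale foliations and escape functions is known from Giroux's theory of convex surfaces \cite{Gir} and from the theory of internal waves \cite{CS}, \cite{CdV}, \cite{DZ}, where it is also combined with positive commutators. The argument of section~\ref{s:inf} is a smooth relative of the use of stresses for generic frameworks \cite{Con2}.

\section{Preliminaries}\label{s:prelim}

\subsection{Immersions and bendings}

Let $\Imm^r$ be the space of $C^r$-immersions $M\to\RR^3$ with the $C^r$-topology, and let $\Imm=\Imm^\infty$. These are Baire spaces. An auxiliary metric on $M$ defines the length $|\xi|$ of covectors and the norms $\|\cdot\|_\nu$ of the Sobolev spaces $H^\nu$.

An immersion $X$ has the metric $g=g_X=dX\cdot dX$, the area element $dA$, the connection $\nabla$, the unit normal $N$, the second fundamental form $h=-dN\cdot dX$ and the curvature $K$. For a symmetric $2$-tensor $S$, let $S^*$ be $(\tr S)g-S$ with raised indices. Then $\langle S^*,S\rangle=2\det S$, and the Gauss and Codazzi equations read $\det h=K$ and $\dv h^*=0$.

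For maps $X,\tau\colon M\to\RR^3$ put $(L_X\tau)_{ij}=\frac12(\partial_iX\cdot\partial_j\tau+\partial_jX\cdot\partial_i\tau)$. We have the classical identity
\begin{equation}\label{e:mid}
g_{X'}-g_{X''}=2L_Z(X'-X''),\qquad Z=\tfrac12(X'+X'').
\end{equation}

\begin{defin}
A solution of $L_X\tau=0$ is an \emph{infinitesimal bending} of $X$. It is \emph{trivial} if $\tau=a\times X+b$ with $a,b\in\RR^3$. An immersion $X\in\Imm$ is \emph{infinitesimally rigid} if all its smooth infinitesimal bendings are trivial.
\end{defin}

\begin{defin}
An immersion $X\in\Imm^3$ is \emph{stably rigid} if there are a neighborhood $\mathcal W\subset\Imm^3$ of $X$ and a constant $C$ such that for any $X',X''\in\mathcal W$ some rigid motion $Q$ satisfies
\[
\|X'-Q\circ X''\|_1\le C\,\|g_{X'}-g_{X''}\|_2 .
\]
\end{defin}
In particular, isometric immersions in $\mathcal W$ are congruent. By its definition, stable rigidity is an open property.

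\subsection{The characteristic flow}

For $X\in\Imm$ consider the function $p(x,\xi)=h^*(\xi,\xi)=h(\xi^\perp,\xi^\perp)$ on $T^*M$, where $\xi^\perp$ is the vector $g$-dual to $\xi$, turned through a right angle. The cone $\cone=\{\xi\ne0: p=0\}$ consists of the covectors whose kernels are asymptotic directions.

Let $H_p$ be the Hamiltonian field of $p$. The field $|\xi|^{-1}H_p$ commutes with positive dilations, so it generates a complete flow $\phi_t$ on $T^*M\setminus0$. It induces a field $V$ on the compact set $\Sigma=\cone/\RR_+$, whose flow we call \emph{the characteristic flow}. The projection $\pi\colon\Sigma\to M$ takes its orbits to asymptotic lines.

\begin{defin}
An immersion $X\in\Imm$ is \emph{regular} if $h$ vanishes nowhere, $dp\ne0$ on $\cone$, and all zeros of $V$ are hyperbolic.
\end{defin}

The next lemma is standard (cf.\ \cite{BGM}).

\begin{lem}\label{l:reg}
Regular immersions form an open dense subset of $\Imm$. The immersions that map no smooth arc onto a straight segment form a residual subset.
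\end{lem}
\begin{proof}
Given a point and a tangent direction, write the surface as the graph of $f(x_1,x_2)$ over the tangent plane, with the $x_1$-axis in this direction. If $q$ is the slope of a direction, then $\Sigma$ is given by $F=f_{11}+2f_{12}q+f_{22}q^2=0$. Up to a nonzero factor, $V$ is the field
\[
\dot x_1=F_q,\qquad \dot x_2=qF_q,\qquad \dot q=-F_{x_1}-qF_{x_2}.
\]
The origin is a zero of $V$ iff $f_{11}=f_{12}=f_{111}=0$ there; at other points of $\Sigma$ clearly $dF\ne0$. At a zero $dF=f_{112}\,dx_2$. If $f_{112}\ne0$, the linear part of $V$ in the coordinates $(x_1,q)$ has trace $-f_{112}$ and determinant $2f_{22}f_{1111}-6f_{112}^2$.

Thus a singular point of $\Sigma$ or a non-hyperbolic zero imposes four conditions on the three-dimensional manifold of directions. So does a straight segment, as it gives $f_{11}=f_{111}=f_{1111}=f_{11111}=0$. The equality $h=0$ imposes three conditions on $M$. By the jet transversality theorem none of these occurs generically. Openness of regularity is clear.
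\end{proof}

For a regular immersion, $\Sigma$ is a smooth closed surface, possibly empty or disconnected, and the pair $(\Sigma,V)$ depends continuously on $X$. Put $M_-=\{K<0\}$. We note three properties.

\begin{enumerate}
\item The involution $\iota(\xi)=-\xi$ acts freely on $\Sigma$ and takes $V$ to $-V$.

\item A point of $M_-$ has four lifts to $\Sigma$, two for each asymptotic direction. Orient $\Sigma$ as the boundary of $\{p\le0\}$ in the bundle of rays. The derivative of $p$ along the fiber circle has alternating signs at the four lifts. Hence \emph{$\pi$ preserves orientation at the lifts of one direction and reverses it at the lifts of the other}. The words ``left'' and ``right'' refer to this orientation and to the direction of $V$.

\item The points over $M_-$ are dense in every nonconstant orbit. Indeed, over $\{K=0\}$ the field $V$ is vertical, while the fibers of $\pi$ are finite.
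\end{enumerate}

We will need a variation formula. Let $p^c$ be a smooth family of functions quadratic in $\xi$, and let $(x,\xi)(t,c)$ be a family of trajectories of $H_{p^c}$ lying in $\{p^c=0\}$. Differentiating the identities $\xi\cdot\dot x=2p^c=0$ and $p^c(x,\xi)=0$ in $c$, we get
\begin{equation}\label{e:var}
\frac{d}{dt}(\xi\cdot\partial_cx)=\dot\xi\cdot\partial_cx-\partial_c\xi\cdot\dot x=(\partial_cp^c)(x,\xi).
\end{equation}

\subsection{Flows on surfaces}

Let $V$ be a smooth vector field with hyperbolic zeros on a closed oriented surface. A \emph{connection} is an unstable separatrix that is also a stable one. Orbits passing just to the left of a connection leave its terminal saddle along an unstable separatrix, \emph{the left successor} of the connection. The right successor is defined similarly. A \emph{cycle} is a periodic sequence of connections, each the left successor of the previous one, or each the right successor. A cycle has a one-sided return map. We call an orbit \emph{recurrent} if it lies in its own $\omega$-limit set and is neither a zero nor a closed orbit.

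We use the following classical facts; see \cite{ABZ}, \cite[Ch.~4]{PM} and, for the last assertion of (F1), \cite{Sch}.

\begin{itemize}
\item[(F1)] An $\omega$-limit set is a zero, a closed orbit, a cycle, or the closure of a recurrent orbit. In the last case it either contains an unstable separatrix, or is a torus without zeros in which all orbits are dense.
\item[(F2)] A recurrent orbit meets a smooth embedded circle transverse to $V$. The circle can be taken in any invariant open set containing the orbit.
\item[(F3)] Let $\Gamma$ be a finite disjoint union of transverse circles. The domain of the first return map to $\Gamma$ has finitely many components, its \emph{branches}. Each is a circle or an open interval, and the endpoints of such an interval tend to saddles without returning to $\Gamma$.
\end{itemize}

\begin{defin}
A \emph{trap} is a compact transverse segment that is mapped into its interior by a forward holonomy map of the flow. An unstable separatrix is \emph{trapped} if it tends to a sink or meets the interior of a trap.
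\end{defin}

Holonomy maps are increasing, so an orbit that meets a trap tends to a closed orbit. Traps and trapped separatrices persist under small perturbations.

The flow is \emph{Morse--Smale} if its zeros and closed orbits are hyperbolic, it has no connections, and every $\alpha$- or $\omega$-limit set is a zero or a closed orbit.

\section{Infinitesimal rigidity of generic surfaces}\label{s:inf}

We use \emph{the semicontinuity lemma} \cite{For}: an upper semicontinuous map from a Baire space to the nonempty closed subsets of a compact metric space is continuous, in the Hausdorff metric, at the points of a residual set.

\begin{thm}\label{t:inf}
Infinitesimally rigid immersions form a residual subset of $\Imm$.
\end{thm}
\begin{proof}
The closed unit ball of $H^2(M,\RR^3)$ is compact in the $H^1$-metric. Let $O(X)$ be the set of infinitesimal bendings of $X$ in this ball. The map $O$ has a closed graph, so it is upper semicontinuous. By the semicontinuity lemma and Lemma~\ref{l:reg}, the following conditions define a residual set:
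\begin{enumerate}
\item $O$ is continuous at $X$;
\item $X$ maps no smooth arc onto a straight segment.
\end{enumerate}

Let $X$ satisfy them, and let $\tau$ be a smooth infinitesimal bending, scaled so that $\tau\in O(X)$. Along the family $X+t\tau$ the first variation of $g$ is zero, and that of $h$ is $B=N\cdot\nabla^2\tau$. Put $\sigma=B^*$. The linearized Codazzi and Gauss equations give $\dv\sigma=0$ and $\langle\sigma,h\rangle=0$. Since $\nabla^2X=hN$, this yields
\begin{equation}\label{e:stress}
\nabla_i(\sigma^{ij}\partial_jX)=0 .
\end{equation}
Therefore $\int\langle\sigma,L_X\tau'\rangle\,dA=0$ for every $\tau'\in H^1$.

Take any smooth $Y\colon M\to\RR^3$. By the first condition there are $\tau_\eps\in O(X+\eps Y)$ that tend to $\tau$ in $H^1$ as $\eps\to0$. Since $L_X\tau_\eps+\eps L_Y\tau_\eps=0$, we have $\int\langle\sigma,L_Y\tau_\eps\rangle\,dA=0$ for $\eps\ne0$. In the limit $\int\langle\sigma,L_Y\tau\rangle\,dA=0$. As $Y$ is arbitrary and $\dv\sigma=0$, it follows that $\sigma^{ij}\nabla_i\nabla_j\tau=0$. The normal component of this equation is $\det B=0$.

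Suppose that $B\ne0$ at some point. Near it $\sigma=\pm e\otimes e$ for a smooth nonvanishing vector field $e$, and \eqref{e:stress} becomes $e(eX)=-(\dv e)\,eX$. Then $X$ maps the integral curves of $e$ to straight segments, contrary to the second condition. So $B\equiv0$.

The rest is classical. The equation $L_X\tau=0$ means that $d\tau=a\times dX$ for a unique smooth $a\colon M\to\RR^3$. The compatibility condition $\partial_1a\times\partial_2X=\partial_2a\times\partial_1X$ forces the vectors $\partial_ia$ to be tangent, and $B_{ij}=N\cdot(\partial_ia\times\partial_jX)$. Hence $a$ is constant and $\tau$ is trivial.
\end{proof}

\section{On surfaces without bounded characteristics}\label{s:est}

In this section we give a dynamical condition under which infinitesimal rigidity implies stable rigidity. We first turn the condition into an estimate for a scalar operator, and then apply the estimate to bendings.

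\begin{defin}
An immersion $X\in\Imm$ is \emph{escaping} if $\sup_{t\in\RR}|\phi_t\xi|=\infty$ for every $\xi\in\cone$.
\end{defin}

\subsection{Escape functions}

The following argument is familiar from the theory of quasi-Anosov maps \cite{Man}, \cite{Lew}.

\begin{lem}\label{l:esc}
An immersion is escaping iff there is $t_*>0$ such that
\begin{equation}\label{e:three}
\max\bigl(|\phi_{t_*}\xi|,|\phi_{-t_*}\xi|\bigr)>3|\xi|\qquad\text{for all }\xi\in\cone .
\end{equation}
In particular, escaping immersions form an open subset of $\Imm$.
\end{lem}
\begin{proof}
Inequality \eqref{e:three} clearly excludes bounded orbits. Conversely, let $X$ be escaping. By compactness of $\Sigma$ there is $t_1$ such that $\max_{|t|\le t_1}|\phi_t\xi|\ge2|\xi|$ on $\cone$. Iterating, for each $\xi$ we find times $u_0=0,u_1,\dots$ with $|u_{n+1}-u_n|\le t_1$ and $|\phi_{u_n}\xi|\ge2^n|\xi|$. These times are unbounded. The first $n$ with $|u_n|\ge t_*$ is at least $t_*/t_1$, and this $u_n$ is within $t_1$ of $\pm t_*$. So the left side of \eqref{e:three} is at least $\mathrm{const}\cdot2^{t_*/t_1}|\xi|$, and any large $t_*$ will do.
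\end{proof}

For $m\ge1$ put
\[
G_m(\xi)=\int_0^{t_*}\bigl(|\phi_t\xi|^m-|\phi_{-t}\xi|^m\bigr)\,dt .
\]
This function is smooth on $T^*M\setminus0$ and positively homogeneous of degree $m$. By \eqref{e:three},
\begin{equation}\label{e:G}
H_pG_m=|\xi|\bigl(|\phi_{t_*}\xi|^m+|\phi_{-t_*}\xi|^m-2|\xi|^m\bigr)\ge|\xi|^{m+1}\qquad\text{on }\cone .
\end{equation}

\subsection{The scalar estimate}

Put $P_Xw=\dv(h^*dw)$. This operator is symmetric in $L^2(dA)$, and its principal symbol is $-p$. Besides the standard pseudodifferential calculus we use Calder\'on's commutator estimate (\cite{Cal}, \cite[\S3.6]{Tay}): for a classical pseudodifferential operator $A$ of order one and a function $b$, the norm of $[A,b]$ in $L^2$ is at most $C_A\|b\|_{C^1}$. The same then holds for a bundle endomorphism $b$, provided that $A$ has a scalar principal symbol.

\begin{prop}\label{p:scalar}
Let $X$ be escaping.
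\begin{enumerate}
\item There is $C$ such that for all $Z\in\Imm$ that are $C^3$-close to $X$ and all smooth $w$
\[
\|w\|_1\le C\bigl(\|P_Zw\|_0+\|w\|_0\bigr).
\]
\item For each $\nu_0$ there is $\delta>0$ such that if $1\le\nu\le\nu_0$ and $w,P_Xw\in H^\nu$, then $w\in H^{\nu+\delta}$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $P=P_X$. For $\nu\ge1$ let $A$ be a symmetric operator of order $m=2\nu-1$ with principal symbol $G_m$. By \eqref{e:G}, the symbol $H_pG_m+Cp^2|\xi|^{2\nu-4}$ of degree $2\nu$ is positive everywhere if $C$ is large. One of the operators $\pm i[P,A]$ has principal symbol $H_pG_m$, and $|\langle[P,A]w,w\rangle|=2|\im\langle Pw,Aw\rangle|$. G\aa rding's inequality therefore gives
\begin{equation}\label{e:gard}
\|w\|_\nu^2\le C\bigl(|\im\langle Pw,Aw\rangle|+\|Pw\|_{\nu-2}^2+\|w\|_0^2\bigr)
\end{equation}
for smooth $w$. Since $|\langle Pw,Aw\rangle|\le C\|Pw\|_{\nu-1}\|w\|_\nu$, we obtain
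\begin{equation}\label{e:nu}
\|w\|_\nu\le C\bigl(\|Pw\|_{\nu-1}+\|w\|_0\bigr).
\end{equation}
The symbols depend smoothly on $\nu$, so the constants are uniform for $\nu\in[1,\nu_0]$.

\emph{The first claim.} Take $\nu=1$ and put $\rho=dA_Z/dA_X$. Then
\[
\rho P_Zw=Pw+\dv_X(b\,dw),\qquad b=\rho h_Z^*-h_X^* ,
\]
where the real symmetric tensor $b$ is $C^1$-small. Let $\tilde A$ be a symmetric operator on $1$-forms with the scalar principal symbol $G_1$. The operator $d\circ A-\tilde A\circ d$ has order one. Hence
\[
|\im\langle b\,dw,d(Aw)\rangle|\le\tfrac12|\langle[\tilde A,b]\,dw,dw\rangle|+C\|b\|_{C^0}\|w\|_1^2\le C\|b\|_{C^1}\|w\|_1^2 .
\]
Also $\|\dv_X(b\,dw)\|_{-1}\le C\|b\|_{C^0}\|w\|_1$. So $P$ can be replaced by $\rho P_Z$ in \eqref{e:gard}, the error being absorbed by the left side. The claim follows as \eqref{e:nu} did.

\emph{The second claim.} By Friedrichs' mollifier lemma, \eqref{e:nu} holds whenever $w\in H^\nu$ and $Pw\in H^{\nu-1}$. Put $D=(1-\Delta)^{1/2}$ and $E=D^\delta(1+\eps D)^{-\delta}$, where $0<\eps,\delta\le1$. For fixed $\eps$ the operator $E$ has order zero, so \eqref{e:nu} applies to $Ew$. The principal symbol of $[P,E]E^{-1}$ is $\pm i\delta H_p\log\bigl(|\xi|/(1+\eps|\xi|)\bigr)$. Thus, uniformly in $\eps$ and $\delta$,
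\[
\|[P,E]w\|_{\nu-1}\le C\delta\|Ew\|_\nu+C\|Ew\|_{\nu-1}.
\]
For small $\delta$ the first term is absorbed by the left side of \eqref{e:nu}. We get $\|Ew\|_\nu\le C(\|Pw\|_\nu+\|w\|_\nu)$, and it remains to let $\eps\to0$.
\end{proof}

\subsection{From infinitesimal to stable rigidity}

\begin{prop}\label{p:system}
Let $X$ be escaping. Then every infinitesimal bending of $X$ of class $H^1$ is smooth. Moreover, for all $Z\in\Imm$ that are $C^3$-close to $X$ and all smooth $\tau$
\begin{equation}\label{e:semi}
\|\tau\|_1\le C\bigl(\|L_Z\tau\|_2+\|\tau\|_0\bigr).
\end{equation}
\end{prop}
\begin{proof}
Let all geometric quantities refer to $Z$, and write $\tau=dZ(v)+wN$. Then
\begin{equation}\label{e:S}
S:=L_Z\tau=\sym\nabla v-wh .
\end{equation}
A variation $2S'$ of the metric changes the curvature by $-\dv\dv S'^*-K\tr S'$. For $S'=\sym\nabla v$ the variation is a Lie derivative, so this expression equals $dK(v)$. That is, $\dv\dv(\sym\nabla v)^*=-\dv(Kv)$. Using $\dv h^*=0$, we derive from \eqref{e:S} that
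\begin{equation}\label{e:Pw}
P_Zw=-\dv(Kv)-\dv\dv S^* .
\end{equation}

Korn's inequality and \eqref{e:S} give $\|v\|_1\le C(\|S\|_0+\|\tau\|_0)$. By \eqref{e:Pw}, $\|P_Zw\|_0\le C(\|S\|_2+\|v\|_1)$. The constants are uniform near $X$, because $g$ is bounded in $C^2$ and $K=\det h$ is bounded in $C^1$. Now \eqref{e:semi} follows from the first claim of Proposition~\ref{p:scalar}.

Let $Z=X$, $S=0$ and $w\in H^\nu$ with $\nu\ge1$. The operator $\sym\nabla$ has an injective symbol, so $v\in H^{\nu+1}$ by \eqref{e:S}. Then $P_Xw\in H^\nu$ by \eqref{e:Pw}, and $w\in H^{\nu+\delta}$ by the second claim of Proposition~\ref{p:scalar}. Repeating this step shows that $w$ and $v$ are smooth.
\end{proof}

\begin{thm}\label{t:crit}
An escaping infinitesimally rigid immersion is stably rigid.
\end{thm}
\begin{proof}
Let $\pr$ be the $L^2$-orthogonal projection onto the six-dimensional space of trivial bendings of $X$. We claim that
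\begin{equation}\label{e:lin}
\|\tau\|_1\le C\bigl(\|L_Z\tau\|_2+\|\pr\tau\|_0\bigr)
\end{equation}
for all smooth $\tau$ and all smooth $Z$ that are $C^3$-close to $X$. Otherwise there are $Z_n\to X$ in $C^3$ and $\tau_n$ with $\|\tau_n\|_1=1$ for which both terms on the right tend to zero. A subsequence of $\tau_n$ converges to some $\tau$, weakly in $H^1$ and strongly in $L^2$. Then $L_X\tau=0$ and $\pr\tau=0$, while $\tau\ne0$ by \eqref{e:semi}. By Proposition~\ref{p:system} this bending is smooth, which contradicts infinitesimal rigidity. By approximation, \eqref{e:lin} extends to $Z$ and $\tau$ of class $C^3$.

Now let $X'$ and $X''$ be $C^3$-close to $X$. By the implicit function theorem, after composing them with motions close to the identity we have $\pr(X'-X)=\pr(X''-X)=0$. Apply \eqref{e:lin} to $\tau=X'-X''$ and $Z=\frac12(X'+X'')$, and use \eqref{e:mid}.
\end{proof}

\section{Stable rigidity of generic surfaces}\label{s:main}

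\begin{thm}\label{t:main}
For every $3\le r\le\infty$, stably rigid immersions form an open and dense subset of $\Imm^r$.
\end{thm}
\begin{proof}
Only density in $\Imm$ needs proof. Let $\mathcal T$ be the set of regular immersions that satisfy two conditions:
\begin{enumerate}
\item every unstable separatrix of the characteristic flow is trapped;
\item if a component $\Sigma_0$ of $\Sigma$ has no zeros, then $\Sigma_0\cup\iota\Sigma_0$ contains a trap.
\end{enumerate}
The set $\mathcal T$ is open. Its density is the content of Lemma~\ref{l:dense}, which we prove in sections \ref{s:push}--\ref{s:end}. Assuming it, we continue with two propositions.

\begin{prop}\label{p:MS}
Let $X\in\mathcal T$. For almost every small $c$ the characteristic flow of the parallel surface $X^c=X+cN$ is Morse--Smale.
\end{prop}
\begin{proof}
For small $c$ we have $X^c\in\mathcal T$, so there are no connections. An $\omega$-limit set cannot contain a trapped separatrix, since the orbit would then itself tend to a sink or to a closed orbit. It cannot be a torus with all orbits dense, by the second condition. By (F1) every $\omega$-limit set is a zero or a closed orbit. Applying $\iota$, we get the same for $\alpha$-limit sets.

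It remains to make the closed orbits hyperbolic. The second fundamental form of $X^c$ is $h-c\,dN\cdot dN$. So, up to a positive factor, the Hamiltonian of $X^c$ is
\[
p^c=p-c\,|dN(\xi^\perp)|^2 .
\]
Thus $\partial_cp^c\le0$, with strict inequality over $M_-$, and $M_-$ is the same for all small $c$.

Near a closed orbit of some $X^c$, consider the return map $R(c,y)$ to the lift of a fixed arc in $M_-$ transverse to the corresponding asymptotic line. Integrating \eqref{e:var} over one turn shows that $\partial_cR\ne0$. Hence the set $\{R(c,y)=y\}$ is locally the graph of a smooth function $c(y)$, whose critical points are exactly the non-hyperbolic closed orbits. Countably many such graphs account for all closed orbits of the family, and Sard's theorem completes the proof.
\end{proof}

\begin{prop}\label{p:MSesc}
A regular immersion whose characteristic flow is Morse--Smale is escaping.
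\end{prop}
\begin{proof}
Over a zero of $V$ the field $H_p$ is radial. It is nonzero because $dp\ne0$, so $|\phi_t\xi|$ is a nonconstant exponential.

Any other orbit tends, in at least one direction of time, to a zero or a closed orbit that is attracting for this direction. We may start the orbit over $M_-$. Choose a vector tangent to $\cone$ whose projection $\delta x$ to $M$ satisfies $\xi\cdot\delta x\ne0$, and transport it by $\phi_t$. The number $\xi\cdot\delta x$ is conserved by \eqref{e:var}; the change of time does not matter, as $\xi\cdot\dot x=0$. On the other hand, by hyperbolicity the image of our vector in $T\Sigma$ tends to zero modulo $V$. Hence $|\xi|^{-1}\xi\cdot\delta x\to0$, and so $|\xi|\to\infty$.
\end{proof}

Thus escaping immersions are dense in $\Imm$, and they form an open set by Lemma~\ref{l:esc}. Its intersection with the residual set of Theorem~\ref{t:inf} is dense. By Theorem~\ref{t:crit} it consists of stably rigid immersions.
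\end{proof}

\begin{cor}\label{c:flex}
Let $X$ belong to the open dense set of Theorem~\ref{t:main}. If $(X_t)_{t\in[0,1]}$ is a continuous path in $\Imm^3$ with $X_0=X$ and $g_{X_t}=g_X$, then all $X_t$ are congruent to $X$.
\end{cor}
\begin{proof}
The set of $t$ for which $X_t$ is congruent to $X$ is closed. It is open because immersions congruent to $X$ are stably rigid.
\end{proof}

\subsection{Corrugations push all orbits to one side}\label{s:push}

\begin{lem}\label{l:dense}
The set $\mathcal T$ is dense in $\Imm$.
\end{lem}

The plan is to destroy recurrent orbits by creating connections one at a time, and then to break the connections so that separatrices become trapped. Parallel surfaces are not suitable here, since each step must preserve the connections already made. So we begin with a monotone perturbation that can be localized.

Call an arc in $M_-$ \emph{short} if it lies in a domain that carries asymptotic coordinates and is mapped onto a graph over a plane. In a flow box $[0,1]\times[-1,1]\subset\Sigma$, orbits are the horizontal segments, and the height $y$ increases to the left of the flow.

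\begin{prop}\label{p:push}
Let $X$ be regular and $r\ge3$. Take finitely many disjoint sets in $M_-$, each a point or a short compact arc transverse to both asymptotic directions. Enclose their lifts in small disjoint flow boxes $\Pi_j$. Then there is a $C^r$-continuous path $X_s\in\Imm$, $|s|\le s_0$, with $X_0=X$ and the following properties. The characteristic flow is unchanged outside the boxes. An orbit that enters $\Pi_j$ at height $y$ leaves it at height
\begin{equation}\label{e:hol}
\eta_{j,s}(y)=y+s\,d_j(y)+o(s),
\end{equation}
uniformly in $y$. The function $d_j$ is smooth and nonnegative, and it is positive on the orbits that meet the enclosed lift.
\end{prop}
\begin{proof}
It suffices to treat one of the sets. Take a smooth function $\chi$ that is positive on it and whose support has all four lifts inside the corresponding boxes. Write the surface as the graph of a function $f$. In asymptotic coordinates $(x,y)$ the Hessian of $f$ becomes $2\mu\,dx\,dy$, where $\mu\ne0$. Replace $f$ by
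\[
f+\eps\lambda^{-2}\chi\cos\lambda\theta,\qquad \theta=x\pm y,\qquad \eps=\lambda^{-r},\qquad\lambda\to\infty .
\]
The perturbation is $O(\lambda^{-2})$ in $C^r$. It changes the Hessian by $\eps b$, where $b$ is the real part of
\[
\bigl(-\chi\,d\theta^2+\lambda^{-1}b'+\lambda^{-2}b''\bigr)e^{i\lambda\theta}
\]
and $b',b''$ are fixed smooth tensors supported in the support of $\chi$.

The slope $q=dy/dx$ of the first family solves $2\mu q+\eps(b_{11}+2b_{12}q+b_{22}q^2)=0$. Put $a=\chi/(2\mu)$. Then $q=\eps q_1+\eps^2q_2+O(\eps^3)$, where
\[
q_1=-\frac{b_{11}}{2\mu}=a\cos\lambda\theta+O(\lambda^{-1}),\qquad
q_2=-\frac{b_{12}q_1}{\mu}=\pm2a^2\cos^2\lambda\theta+O(\lambda^{-1}).
\]
The $k$-th derivatives of $q_1$ and $q_2$ are $O(\lambda^k)$. By Taylor's formula, the solution that enters the box at height $y$ is
\[
y+\eps y_1+\eps^2\int^x(q_2+y_1\,\partial_yq_1)\,dx+O(\eps^3\lambda^2),\qquad y_1=\int^xq_1\,dx ,
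\]
where the integrals are taken along the unperturbed line.

Integration by parts gives $y_1=\lambda^{-1}a\sin\lambda\theta+O(\lambda^{-2})$. Repeated integration by parts shows that at the exit from the box $y_1=O(\lambda^{-k})$ for every $k$. Also $y_1\,\partial_yq_1=\mp a^2\sin^2\lambda\theta+O(\lambda^{-1})$. The mean of $2\cos^2-\sin^2$ is $\frac12$, and $\eps\lambda^2\to0$. Hence the holonomy of the first family, and by symmetry that of the second, are
\[
y\mapsto y\pm\frac{\eps^2}2\int a^2\,dx+o(\eps^2),\qquad
x\mapsto x\pm\frac{\eps^2}2\int a^2\,dy+o(\eps^2),
\]
with the same sign in both formulas.

So in $M$ one family is deflected counterclockwise and the other clockwise. Since $\pi$ preserves orientation over one family and reverses it over the other, the orbits in all four boxes are deflected to the same side. Put $s=\eps^2$ for the choice of sign that deflects them to the left, and $s=-\eps^2$ for the other choice.
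\end{proof}

Any neighborhood of $X$ in $\Imm$ contains all smooth immersions that are $C^r$-close to $X$, for some $r$. So these paths can be kept inside any such neighborhood.

\subsection{Creating traps}

\begin{prop}\label{p:trap}
For a regular immersion, each of the following can be achieved by an arbitrarily small perturbation.
\begin{enumerate}
\item If the left successor of a connection is trapped, the unstable separatrix that forms the connection becomes trapped.
\item If $\Lambda$ is a cycle, one of the unstable separatrices that form $\Lambda$ or $\iota\Lambda$ becomes trapped.
\item If $\Lambda$ is a closed orbit, a trap appears near $\Lambda$ or $\iota\Lambda$. If moreover $\Lambda=\omega(\gamma)$ for an unstable separatrix $\gamma$, then $\gamma$ becomes trapped.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Lambda$ be a connection, a cycle or a closed orbit, and let $z\in\Lambda$ lie over $M_-$. To \emph{push at $z$} means to apply Proposition~\ref{p:push} to the point $\pi(z)$, with boxes so small that each meets $\Lambda$ at most in the horizontal segment through its lift. Then for small $s>0$, an orbit that enters a box on this segment or to its left leaves strictly to its left.

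In the first case, push at a point of the connection with $s>0$. The separatrix now passes the terminal saddle on the left, arbitrarily close to it. So it follows the left successor and is trapped.

In the other two cases, let $R\colon(0,y_0]\to(0,\infty)$ be a one-sided return map on a transversal to $\Lambda$. Changing the sign of $s$ if necessary, assume that it is defined on the left side.

Suppose first that $R(y_0)<y_0$. Push at a point just before the transversal. For small $s>0$ the return map $R_s$ is still defined on $(0,y_0]$. Near $0$ this holds because orbits stay to the left of $\Lambda$ and the flow near the saddles is unchanged; elsewhere it holds by continuity. We have $R_s(y_0)<y_0$, and $y_s:=\inf R_s$ is positive and tends to zero with $s$. Thus $[y_s/2,y_0]$ is a trap.

If $\Lambda$ is a cycle, the unstable separatrix through the pushed point now meets the transversal at a small positive height $y'$. It enters the interior of the trap $[\min(y',y_s)/2,\,y_0]$. If $\Lambda=\omega(\gamma)$ is a closed orbit, take the side from which $\gamma$ approaches it. There $R(y_0)<y_0$, and for small $s$ the separatrix $\gamma$ meets the interior of the trap.

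If $R(y)>y$ for some small $y$, apply the same argument to $\iota\Lambda$, whose return map is $R^{-1}$. Finally, let $R$ be the identity. Choose $y_0$ so that the closed orbit through it is not $\iota\Lambda$. Take a point on this orbit, over $M_-$, whose projection has no lift on $\Lambda$. A push at it with $s<0$ preserves $\Lambda$ and gives $R(y_0)<y_0$, which returns us to the case already treated.
\end{proof}

\subsection{Creating connections}

\begin{prop}\label{p:connect}
Let the characteristic flow of a regular immersion have a recurrent orbit $\ell$.
\begin{enumerate}
\item If $\ell\subset\omega(\gamma)$ for an unstable separatrix $\gamma$, then an arbitrarily small perturbation preserves all connections and turns $\gamma$ into a new one.
\item If $\ell$ lies in a torus without zeros in which all orbits are dense, then an arbitrarily small perturbation creates a closed orbit in this torus.
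\end{enumerate}
\end{prop}
\begin{proof}
\emph{The transversal.} Let $F_0$ be the union of the zeros and the connections. By (F2), $\ell$ meets a transverse circle disjoint from $F_0$. Put this circle in general position with its image under $\iota$. Near a crossing the two curves are graphs over the height in a flow box. Replace them by their maximum and minimum, smoothed and moved slightly apart, and do so $\iota$-equivariantly. We obtain an $\iota$-invariant disjoint union $\Gamma$ of transverse circles that meets $\ell$ and avoids $F_0$. Orient $\Gamma$ to the left of the flow.

Let $U$ be the open set formed by the orbits that meet $\Gamma$, and put $F=F_0\cup\partial U$. The set $F$ is closed, nowhere dense, disjoint from $U$, and invariant under the flow and under $\iota$.

\emph{The perturbation.} Given $x\in\Gamma$, choose two points on its orbit, one slightly before $x$ and one slightly after, whose projections lie in $M_-$ and have no lifts in $F$. This is possible. Indeed, as a point $z$ moves along the orbit, the lifts $z$ and $\iota z$ stay in $U$. The other two lifts move transversally to the flow, so they lie in $F$ only for a nowhere dense set of $z$.

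Through each projection draw a short arc of a curvature line of the positive principal curvature, with no lifts in $F$. It is transverse to both asymptotic directions. By compactness, finitely many arcs suffice to ensure that every orbit crosses the interior of a lifted arc just before and just after each visit to $\Gamma$. Moving the arcs slightly onto distinct curvature lines, we make them disjoint. Now apply Proposition~\ref{p:push} with boxes disjoint from $F$. All connections are preserved.

Only the maps $\eta_{j,s}$ matter for the behavior of orbits. So we may assume that inside $\Pi_j$ the new orbits are the graphs $u\mapsto y+\psi(u)(\eta_{j,s}(y)-y)$, where $\psi$ increases from $0$ to $1$, is flat at the ends of $[0,1]$ and has $\psi'>0$ inside. By \eqref{e:hol} they are orbits of a field
\[
V_s=V+sW+o(s),
\]
with the remainder estimated in $C^0$. The field $W$ vanishes or points to the left of $V$, and it is nonzero on the lifted arcs. The variational equation and Gronwall's inequality now give the following.
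\begin{itemize}
\item[$(*)$] Near a compact orbit arc that crosses a lifted arc, the holonomy of $V_s$ between fixed transversals exceeds that of $V$ by $s\delta+o(s)$, where $\delta$ is continuous and positive.
\end{itemize}

\emph{Monotonicity of the return map.} Let $T$ be the first return map of $V$ to $\Gamma$. We claim that there is $c>0$ such that, for small $s_0$, each branch $I$ of $T$ has a continuation $I_s$ carrying a return map $T_s$ of $V_s$, both continuous in $s\in[-s_0,s_0]$, with two properties.
\begin{itemize}
\item[(a)] The endpoints of $I_s$ lie on stable separatrices of $V_s$. Their displacement from the endpoints of $I$ has the sign opposite to that of $s$.
\item[(b)] $(T_s(x)-T(x))/s\ge c$ for $x\in I\cap I_s$ and $s\ne0$.
\end{itemize}

On a compact part of $I$ this is $(*)$. Let $e$ be an endpoint of $I$, and let $e'$ be the corresponding endpoint of $T(I)$. By (F3) for $V$ and for $-V$, the point $e$ lies on a stable separatrix and $e'$ on an unstable one. Every box lies in $U$ or is disjoint from $\overline U$. By compactness there is $t_0$ such that every point of a box in $U$ reaches $\Gamma$ within time $t_0$, forward or backward. Place transversals at time $t_0+1$ after $e$ and at time $t_0+1$ before $e'$.

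Between these transversals, the returning arcs that start near $e$ meet no boxes. Neither does the orbit of $e$ after the first transversal. Consequently, near $e$ we have
\[
T_s=\beta'_s\circ T\circ\beta_s ,
\]
where $\beta_s$ and $\beta_s'$ are increasing maps defined in two-sided neighborhoods of $e$ and $e'$. By $(*)$ both have the form $\mathrm{id}+s\delta+o(s)$ with $\delta>0$. The new endpoint is $\beta_s^{-1}(e)$, which gives (a). Since $T$ is increasing, (b) follows as well.

\emph{The first claim.} Let $x_0,x_1,\dots$ be the successive intersections of $\gamma$ with $\Gamma$. They have infinitely many accumulation points, because $\ell\cap\Gamma$ is infinite. Continue them by setting $x_{n+1}(s)=T_s(x_n(s))$, where $x_0(s)$ is the first intersection of the perturbed separatrix with $\Gamma$.

Suppose that $\gamma$ is not a connection for any $|s|\le s_0$. Then by (a) the points $x_n(s)$ never hit the endpoints of branches. By the intermediate value theorem and induction, each $x_n(s)$ is defined for all $s$ and stays in the continuation of the branch containing $x_n$. We compare points on the universal covers of the circles. By $(*)$ we have $x_0(-s_0)<x_0<x_0(s_0)$. If the same inequalities hold for $x_n$, then by (a) the segment $J_n=[x_n(-s_0),x_n(s_0)]$ lies in a branch of $T$. By (b),
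\[
T(J_n)\subset J_{n+1},\qquad [x_{n+1}-cs_0,\;x_{n+1}+cs_0]\subset J_{n+1}.
\]

Thus all iterates of $T$ are defined on the $cs_0$-neighborhood of every $x_n$, $n\ge1$. Let $\Omega$ be the interior of the set on which all iterates of $T$ are defined; then $T(\Omega)\subset\Omega$. The points $x_n$ lie in finitely many components of $\Omega$, so one of these components is mapped into itself by some $T^k$.

If it is an interval, then by monotonicity $(x_n)$ has at most $k$ accumulation points, a contradiction. If it is a circle, the orbits through it fill a component of $\Sigma$ without zeros. This is also impossible, since $\gamma$ starts at a saddle.

\emph{The second claim.} The return map to a circle of $\Gamma$ in the torus is a diffeomorphism with irrational rotation number. By (b), its lift strictly increases when we pass from $s=0$ to $s>0$. An irrational rotation number then strictly increases too. By the intermediate value theorem it takes a rational value for some small $s$, which gives a closed orbit.
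\end{proof}

\subsection{All separatrices can be trapped}\label{s:end}

\begin{proof}[Proof of Lemma~\ref{l:dense}]
Let $\mathcal U\subset\Imm$ be open and nonempty. By Lemma~\ref{l:reg} we may shrink it so that it consists of regular immersions with the same numbers of saddles and of components of $\Sigma$. Let $n(X)$ be the number of trapped unstable separatrices plus the number of components that contain a trap. This function is bounded and lower semicontinuous. Choose $X\in\mathcal U$ with the largest $n(X)$ and, among those, with the largest number of connections. Then no small perturbation of $X$ traps a new separatrix or creates a trap in a new component. We show that $X\in\mathcal T$.

By the second part of Proposition~\ref{p:trap}, there are no cycles. Suppose that an unstable separatrix $\gamma$ is neither trapped nor a connection. By (F1), $\omega(\gamma)$ is a closed orbit or contains a recurrent orbit. The former is excluded by the third part of Proposition~\ref{p:trap}. In the latter case Proposition~\ref{p:connect} adds a connection without decreasing $n$, contrary to the choice of $X$.

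So every unstable separatrix is trapped or is a connection. If there were a connection, its sequence of left successors would reach a trapped separatrix, because there are no cycles. The first part of Proposition~\ref{p:trap} would then increase $n$. Hence all unstable separatrices are trapped.

Finally, let $\Sigma_0$ be a component without zeros, and suppose that $\Sigma_0\cup\iota\Sigma_0$ contains no trap. By (F1) and Proposition~\ref{p:connect}, $\Sigma_0$ has a closed orbit, possibly after a small perturbation. The third part of Proposition~\ref{p:trap} then increases $n$, a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{t:main}.

\end{document}
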